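\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ti}{\tilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\gam}{\gamma}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\slt}{\mathfrak{sl}_2(\R)}
\newcommand{\spr}[2]{\langle #1 , #2 \rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}

\numberwithin{equation}{section}

\begin{document}

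\title[Flat Bands and Indefinite Weights]{Dense Point Spectrum for Magnetic Fields of One
Variable, Flat Bands, and Indefinite Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a planar Schr\"odinger operator whose magnetic field depends on only one
Cartesian coordinate can have dense point spectrum in $[0,\infty)$. In fact, any countable set of
positive energies can be turned into eigenvalues by an arbitrarily small smooth vector potential.
Moreover, the bound on the group velocity is the only local restriction on an analytic band function.

The proofs rest on an approximation theorem, with polynomial bounds, for transfer matrices
depending on a parameter. As a further application we find a weight $w$ with values $\pm1$ for which
almost every complex number, and almost every real number, is an eigenvalue of
$-\psi''-\psi=\lam w\psi$. In particular, an indefinite Sturm--Liouville operator can have empty
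resolvent set.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:int}

The subject of this paper is the Hamiltonian
\be\label{defH}
H=-\partial_x^2+(-i\partial_y-A(x))^2
\ee
in $L^2(\R^2)$, which describes a charged particle in a magnetic field $B=A'$ depending on $x$ only.
For a constant nonzero field its spectrum consists of the Landau levels. In 1985 Iwatsuka \cite{iw}
discovered that suitable variations of the field spread these levels into absolutely continuous bands,
and it was subsequently conjectured that every variation will do so (see \cite[Sect.~6.5]{cfks}).
Further classes of fields were studied by M\u{a}ntoiu and Purice \cite{mp}, Exner and
Kova\v{r}\'{\i}k \cite{ek}, Leschke, Warzel, and Weichlein \cite{lww}, Tu\v{s}ek \cite{tu}, and
recently by Maichine \cite{ma}.

The common starting point of these works is the Fourier transform in $y$, which turns $H$ into the
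direct integral of the operators
\be\label{defHk}
H(k)=-\frac{d^2}{dx^2}+(k-A(x))^2, \qquad k\in\R.
\ee
A number $E$ is an eigenvalue of $H$ precisely if it is an eigenvalue of $H(k)$ for a set of $k$ of
positive measure. When $|A(x)|\to\infty$, the spectrum of $H(k)$ is discrete and depends analytically
on $k$, so that such a flat band can be detected in the limit $k\to\pm\infty$.

This approach breaks down for fields of mean zero with a bounded vector potential. Here the operators
$H(k)$ have essential spectrum and their eigenvalues need not continue to large $k$. If $A$ is
periodic, the spectrum of $H$ is absolutely continuous by a theorem of Birman and Suslina \cite{bs}.
For general bounded $A$ it has, as far as we know, remained open whether there can be any eigenvalues.
Nor are we aware of a nonconstant field $B(x)$ of any kind with infinitely many of them. This should
be compared with radial fields, for which dense point spectrum was found by Miller and Simon
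\cite{ms}. In that case the fibers are labeled by a discrete parameter, and an eigenvalue of a single
fiber is all one needs.

We will show that for bounded $A$ absolute continuity fails, and that there is no restriction at all on
where the eigenvalues can be: every countable subset of $(0,\infty)$ consists of eigenvalues of $H$ for
some smooth $A$ which is as small as we please, together with any given number of its derivatives.
We should stress that our fields change sign. We make no claim about fields of one sign, which form
the original setting of \cite{iw}.

What makes this possible is that $H(k)-H(l)=(k-l)(k+l-2A)$ has no definite sign. The same feature is
present in the Sturm--Liouville problem
\be\label{indef}
-\psi''+V\psi=\lam w\psi
\ee
with a weight $w$ which changes sign. The associated operator is self-adjoint only in a Krein space, and
a basic question of the theory is whether its resolvent set is always nonempty. Affirmative answers
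were given under various hypotheses by \'Curgus and Langer \cite{cl}, Karabash and Trunk \cite{kat},
and Behrndt and Philipp \cite{bp}, and for periodic coefficients by Philipp \cite{ph}. We will see that
in general the answer is negative, even for $V=-1$ and $|w|=1$. Indeed, the eigenvalues can fill an
open set of full measure.

To produce one square integrable solution of a one-dimensional equation is easy, and Naboko \cite{na}
and Simon \cite{si} have shown how to produce countably many by taking them into account one after
the other. We will follow this pattern. However, we have to treat a continuum of equations with a
single coefficient. Moreover, a decaying solution is unstable, so that errors must be corrected again
and again, and the corrections must be short enough not to destroy square integrability.

Our tools for this come from control theory. Steering a continuum of systems by means of Lie brackets and
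polynomial approximation is the idea of ensemble control (Li and Khaneja \cite{lk}), and we will use
the saturation technique of Jurdjevic and Kupka \cite{jk}. The quantitative part is a commutator
recursion of Solovay--Kitaev type (see \cite{dn}; versions which proceed order by order appear in
\cite{bhc}, \cite{gs}). Such recursions normally require exact inverses, which we do not have since $x$
cannot run backwards. For unitary groups this requirement was removed in \cite{bg} by averaging over
conjugates. This does not work in $\mathrm{SL}_2(\R)$, whose Lie algebra contains an invariant cone,
and we will use a fixed point argument combined with a small loss in the radius of analyticity instead.
The outcome is a general criterion, Theorem~\ref{thm:main}, from which we will derive our main results,
Theorems~\ref{thm:dense}, \ref{thm:germ}, and~\ref{thm:indef}.

\section{Wronskians, transfer matrices, and controllability}
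\label{sec:setup}

Both of our problems are of the form
\be\label{ode}
-\psi''+q(w(x),z)\psi=0, \qquad q(a,z)=q_0(z)+q_1(z)a+q_2(z)a^2,
\ee
where $z$ is a parameter and the real function $w$ is at our disposal. We will assemble $w$ from
finite pieces. A \emph{word} is a measurable function $w:(0,|w|)\to[-1,1]$, where from now on
$|w|\in[0,\infty)$ denotes its length. The concatenation $vw$ is the word $w$ followed by $v$. We fix a
class $\cW$ of words which contains the empty word and is closed under concatenation, and only words
from $\cW$ will be used.

Abbreviate
$$
e_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad
e_-=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad
h=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
$$
such that $[e_+,e_-]=h$ and $[h,e_\pm]=\pm2e_\pm$. The transfer matrix, which acts on $(\psi,\psi')$,
is given by
\be\label{defT}
T_w'(x)=\big(e_++q(w(x),z)e_-\big)T_w(x),\qquad T_w(0)=I.
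\ee
We set $T_w=T_w(|w|)$ and note $T_{vw}=T_vT_w$. If $T$, $\ti T$ belong to two potentials $q$, $\ti q$,
then the entries of $T^{-1}\ti T$ are Wronskians of solutions of the two equations. The formula
$W(\psi,\ti\psi)'=(\ti q-q)\psi\ti\psi$ (see, e.g., \cite[Sect.~2 and Lem.~5.1]{kt}, where it is used
for differences which change sign) takes the form
\be\label{wronski}
(T^{-1}\ti T)'=(\ti q-q)\,T^{-1}e_-\ti T.
\ee

Next we describe the dependence on $z$. A \emph{disc} is a triple $q_0,q_1,q_2$ of convergent power
series in $z$ over a specified field, $\R$ or $\C$. It carries a \emph{weight} $M\in\N$, which equals
one unless stated otherwise. A \emph{jet} is a triple in $\R[z]/(z^2)$ and has weight zero.
A \emph{system} is a finite list of discs and jets, called its components. Other weights and jets will
be needed only as auxiliary devices in Section~\ref{sec:add}.

Given a system with weights $M_j$ and a radius $r>0$, let $\cM_r$ be the real Banach algebra of all
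tuples $F=(F_j)$, where $F_j=\sum_nF_{j,n}z^n$ is a $2\times2$ matrix whose entries are of the same kind
as the $j$-th component, with finite norm
\be
\|F\|_r=\max_j\sum_n\|F_{j,n}\|\,r^{M_jn}.
\ee
Here $\|F_{j,n}\|$ is the operator norm. Scalar tuples are regarded as multiples of $I$, and we only
consider radii for which $q_0,q_1,q_2$ have finite norm. Then (\ref{defT}) is an equation in $\cM_r$.

We assign the \emph{degree} $M_jn$ to the term $F_{j,n}z^n$ and denote by $\pi_d$ the projection onto the
terms of degree at most $d$. Both $\pi_d$ and $1-\pi_d$ are contractions, and for $r'\le r$ we have
\be\label{scale}
\|F\|_r\le(r/r')^d\|F\|_{r'}\ \text{ if }\pi_dF=F,\qquad
\|F\|_{r'}\le(r'/r)^d\|F\|_r\ \text{ if }\pi_dF=0.
\ee
Let $\fg_r$ be the Lie algebra of traceless elements of $\cM_r$ and $\fp_d=\pi_d\fg_r$. The spaces
$\fp_d$ are finite dimensional and their union is dense in $\fg_r$. By cutting $(0,|w|)$ into short
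intervals and taking logarithms we see that for every $\eta>0$
\be\label{cut}
T_w^{-1}=e^{X_J}\cdots e^{X_1},\qquad X_i\in\fg_r,\quad\|X_i\|_r\le\eta,\quad J\le C(1+|w|),
\ee
where $C$ does not depend on $w$.

Finally, our words will depend on parameters from a metric space $P$. The bounded Lipschitz maps
$F:P\to\cM_r$ form a Banach algebra with norm
$$
\tn{F}_r=\sup_{p\in P}\|F(p)\|_r+\mathrm{Lip}(F).
$$
Subsets of $\fg_r$ carry the metric of $\|\cdot\|_r$.

\begin{definition}\label{def:ctrl}
A \emph{family} on $P$ is a map $p\mapsto w_p\in\cW$ such that all $w_p$ have the same length and
$p\mapsto w_p$ is Lipschitz with values in $L^1$. Its \emph{cost} (at radius $r$) is the maximum of this
length, this Lipschitz constant, and $\sup_{p,x}\|T_{w_p}(x)\|_r$. A single word is a family on a point.

A map $P\to\cM_r$ is \emph{attainable} if it is a limit in $\tn{\cdot}_r$ of transfer matrices
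$p\mapsto T_{w_p}$ of families. We denote by $\fl_r$ the set of all $X\in\fg_r$ for which
$[-1,1]\ni t\mapsto e^{tX}$ is attainable, and call the system \emph{controllable at radius $r$} if
$\fl_r=\fg_r$.
\end{definition}

\noindent
The set $\fl_r$ is a closed Lie algebra. This and a few related facts are collected in
Lemma~\ref{lem:lie}. Note that controllability is a purely qualitative property, which puts no bound on
the length of the words involved. Nevertheless, it is all we need.

\begin{theorem}\label{thm:main}
Let a finite or infinite sequence of discs be given and suppose that, for every $m$, the system formed by
the first $m$ discs is controllable at some radius greater than one. Then there is a function $w$ on
$(0,\infty)$, obtained by concatenating a sequence of words from $\cW$, such that for each of the discs
the solution of (\ref{ode}) with $\psi(0,z)=0$, $\psi'(0,z)=1$ satisfies
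\be
\sup_{|z|\le1}\int_0^\infty|\psi(x,z)|^2dx<\infty.
\ee
\end{theorem}

\noindent
We postpone the proof to Section~\ref{sec:constr}. Extending $w$ as an even and $\psi$ as an odd
function, we obtain solutions in $L^2(\R)$. They lie in $H^2(\R)$, since the potential is bounded.

\section{Flat bands}
\label{sec:flat}

We now return to the operators (\ref{defH}) and (\ref{defHk}), defined by their quadratic forms. Let us
first record a necessary condition, which does not require the eigenvalues to be isolated.

\begin{lemma}\label{lem:vel}
Let $A$ be real and continuous, and let $\cE$ be a differentiable function on an open interval such that
$\cE(k)$ is an eigenvalue of $H(k)$, with real normalized eigenfunction $\psi_k$. Then, for all but
countably many $k$,
\be\label{vel}
\cE'(k)=2\spr{\psi_k}{(k-A)\psi_k}\qquad\text{and}\qquad\cE'(k)^2<4\cE(k).
\ee
\end{lemma}

\begin{proof}
The form domain of $H(k)$ does not depend on $k$, and hence
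$$
(\cE(k)-\cE(l))\spr{\psi_l}{\psi_k}=(k-l)\spr{\psi_l}{(k+l-2A)\psi_k}.
$$
The subset $\{(k,\psi_k)\}$ of the separable space $\R\times L^2(\R)$ has at most countably many isolated
points. At any other point we can divide by $k-l$ and let $(l,\psi_l)\to(k,\psi_k)$ to obtain the first
claim. The second follows from $\|(k-A)\psi_k\|^2=\cE(k)-\|\psi_k'\|^2<\cE(k)$.
\end{proof}

\noindent
In particular, a band can be flat only for $k$ between $\inf A$ and $\sup A$. For small $A$ this leaves
a short interval around $k=0$, and this is where our eigenvalues will come from. We write
$\|A\|_{C^\nu}=\max_{0\le i\le\nu}\|A^{(i)}\|_\infty$.

\begin{theorem}\label{thm:dense}
Let $\Sigma\subset(0,\infty)$ be countable, $\nu\in\N$, and $\eps>0$. Then there is a real even
$A\in C^\infty(\R)$ with $\|A\|_{C^\nu}\le\eps$ such that every $E\in\Sigma$ is an eigenvalue of $H(k)$
for all $k$ in some interval $[-\rho_E,\rho_E]$, $\rho_E>0$. Consequently, every $E\in\Sigma$ is an
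eigenvalue of $H$ of infinite multiplicity.
\end{theorem}

\noindent
Since the eigenvalues of $H$ are always positive and countable in number, the assumption on $\Sigma$
cannot be weakened. Our second result is a converse of Lemma~\ref{lem:vel}.

\begin{theorem}\label{thm:germ}
Let $\cE$ be real analytic near $k_0\in\R$ with $\cE'(k_0)^2<4\cE(k_0)$, and set $a=k_0-\cE'(k_0)/2$.
Then for all $\nu\in\N$, $\eps>0$ there is a real even $A\in C^\infty(\R)$ with $\|A-a\|_{C^\nu}\le\eps$
such that $\cE(k)$ is an eigenvalue of $H(k)$ for all $k$ in a neighborhood of $k_0$.
\end{theorem}

\noindent
To place these theorems in the setting of Section~\ref{sec:setup}, assume $\eps\le1$ and let $\cW$
consist of all real $w\in C_c^\infty((0,|w|))$ with $\|w\|_{C^\nu}<\eps$. Denote by $D(\cE,k_0,\rho)$ the
real disc given by
\be\label{magdisc}
q(a,z)=(k-a)^2-\cE(k),\qquad k=k_0+\rho z.
\ee
The essential point is that a new energy can be added at an arbitrarily small loss in the size of the
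previous discs. The empty system is considered controllable.

\begin{lemma}\label{lem:add}
\begin{enumerate}
\item[(i)] Let $m\ge0$, let $E_1,\dots,E_{m+1}$ be distinct positive numbers, and let $0<\theta<1$. If the
system $D(E_j,0,\rho_j)$, $j\le m$, is controllable at radius one, then so is the system consisting of
$D(E_j,0,\theta\rho_j)$, $j\le m$, and $D(E_{m+1},0,\rho)$ for some $\rho>0$.
\item[(ii)] Let $\cE$ be real analytic near $k_0$ with $\cE'(k_0)=2k_0$ and $\cE(k_0)>k_0^2$. Then
$D(\cE,k_0,\rho)$ is controllable at radius one for some $\rho>0$.
\end{enumerate}
\end{lemma}

\noindent
This lemma will be established in Section~\ref{sec:add}.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Enlarging $\Sigma$, we can assume that it is an infinite sequence $E_1,E_2,\dots$ of distinct numbers.
Choose $\theta_m\in(0,1)$ with $\prod_m\theta_m>0$ and apply Lemma~\ref{lem:add}~(i) with
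$\theta=\theta_m$ for $m=0,1,2,\dots$. The size of the $j$-th disc decreases to some $\rho_j>0$, and the
system $D(E_j,0,\rho_j)$, $j\le m$, is controllable at radius $\prod_{i\ge m}\theta_i^{-1}>1$. Let $A$ be
the even extension of the function provided by Theorem~\ref{thm:main}. It is smooth, since every word
vanishes near its endpoints, and $H(k)$ has an eigenfunction $\psi_j(\cdot,k)$ with eigenvalue $E_j$ and
uniformly bounded norm for $|k|\le\rho_j$. Hence the functions
$$
\int_{-\rho_j}^{\rho_j}g(k)\psi_j(x,k)e^{iky}dk,\qquad g\in L^2(-\rho_j,\rho_j),
$$
form an infinite dimensional subspace of the kernel of $H-E_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:germ}]
Subtracting $a$ from both $k$ and $A$ we can assume $a=0$. Then Lemma~\ref{lem:add}~(ii) applies, the disc
$D(\cE,k_0,\rho/2)$ is controllable at radius two, and it remains to invoke Theorem~\ref{thm:main}.
\end{proof}

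\begin{remark}
Our construction neither excludes eigenvalues outside $\Sigma$ nor yields a field which tends to zero at
infinity. We do not know whether either can be achieved in Theorem~\ref{thm:dense}.
\end{remark}

\section{Application to indefinite weights}
\label{sec:app}

For the problem (\ref{indef}) controllability is much easier to verify, and it holds on discs of any size.

\begin{theorem}\label{thm:indef}
There are an even function $w:\R\to\{-1,1\}$, with finitely many jumps on bounded intervals, and an open
set $\Omega\subset\C$ such that $\C\setminus\Omega$ has zero area, $\R\setminus\Omega$ has zero length, and
\be
-\psi''-\psi=\lam w\psi
\ee
has a nontrivial solution in $H^2(\R)$ for every $\lam\in\Omega$.
\end{theorem}

\begin{proof}
By Vitali's covering theorem there are disjoint compact intervals in $\R\setminus\{0\}$, of length at
most one, which cover almost all of $\R$. The closed discs having these intervals as diameters are
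disjoint, and only finitely many of them meet any compact subset of the open upper half plane. So the
rest of this half plane is open, and we can exhaust it, up to a null set, by further disjoint closed
discs. Let $\Omega$ be the union of the interiors of all these discs and of their complex conjugates.
We parametrize the $j$-th disc by $\lam=\lam_j+\rho_jz$, $|z|\le1$, and regard $q(a,z)=-1-\lam a$ as a
real disc if $\lam_j\in\R$ and as a complex one otherwise. Let $\cW$ be the class of step functions with
values $\pm1$. Since eigenvalues come in conjugate pairs, it suffices to verify the hypothesis of
Theorem~\ref{thm:main}.

Fix $m$ and choose $1<r<\ti r$ such that the first $m$ closed discs and their conjugates remain disjoint,
and avoid $0$, after their radii have been multiplied by $\ti r$. We use Lemma~\ref{lem:lie} and its
notation. Set $X_0=e_+-e_-$ and $X_\pm=X_0\mp\lam e_-$. For $t\ge0$ the matrices $e^{tX_\pm}$ are transfer
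matrices. By the product formula (\ref{trotter}), $e^{tX_0}$ is attainable for $t\ge0$ and hence, being
periodic, for all $t\in\R$. Since $-X_\pm=X_\mp-2X_0$, the same formula shows that $e^{-tX_\pm}$ is
attainable. Thus $e^{tX_0},e^{tX_\pm}\in\Gamma$ for all $t\in\R$.

Moving one jump gives a family with transfer matrix $\gam(s)=e^{(1-s)X_-}e^{(1+s)X_+}$, for which
$\gam(0)^{-1}\gam'(0)=-2\lam e^{-X_+}e_-e^{X_+}$. Therefore $\lam e_-\in\fl_r$. Taking two commutators
with $X_0$ we obtain $\lam\in\cB$, and so $\cB$ contains $\lam Q(\lam)$ for every real polynomial $Q$.
Now let $f$ be any tuple of scalar polynomials, extended to the conjugate discs by
$f(\bar\lam)=\overline{f(\lam)}$. By Runge's theorem $f/\lam$ is a uniform limit of polynomials on the
discs enlarged by $\ti r$, and by symmetry these polynomials can be chosen real. Cauchy's estimates give
convergence in $\|\cdot\|_r$. Hence $f\in\cB$ and $\fl_r=\fg_r$.
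\end{proof}

\noindent
As the spectrum is closed, we arrive at

\begin{corollary}
For this weight the operator $w\,(-\frac{d^2}{dx^2}-1)$ in $L^2(\R)$, with domain $H^2(\R)$, has empty
resolvent set. Moreover, $1$ is an eigenvalue of the self-adjoint operator $-\frac{d^2}{dx^2}-\lam w$ for
almost every $\lam\in\R$.
\end{corollary}

\section{Approximation at polynomial cost}
\label{sec:poly}

In this section we show that one approximation of fixed accuracy and fixed degree already yields exact
interpolation to every degree $d$, at a cost which is polynomial in $d$. The system is arbitrary, and all
constants are absolute unless stated otherwise. A degree $d\in\N$ is called \emph{admissible} if it is a
multiple of the weights of all discs.

We say that $\mathrm P(d,r,\delta,L)$ holds if there is a family on the ball
$\{X\in\fp_d:\|X\|_r\le1\}$, of cost at most $L$, whose transfer matrix $\Phi(X)$ satisfies
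\be
\tn{\Phi-\exp}_r\le\delta.
\ee
We will repeatedly use that the concatenation of $n$ families of cost at most $L$, whose transfer matrices
are bounded by $4$, has cost at most $n4^nL$.

The first step doubles the degree at the expense of accuracy.

\begin{lemma}\label{lem:comm}
For every $\delta'>0$ there are $\delta>0$ and $N$, depending only on $\delta'$, such that
$\mathrm P(d,r,\delta,L)$ implies $\mathrm P(2d,r,\delta',NL)$ for every admissible $d$.
\end{lemma}

\begin{proof}
Let $\tau$ be the scalar tuple which equals $r^{-d}z^{d/M_j}$ on the discs and zero on the jets. Every
$X\in\fp_{2d}$ can be written as
$$
X=\pi_dX+\tau\,(\alpha e_++\beta e_-+\gam h),
$$
where the matrix in parentheses lies in $\fp_d$, depends linearly on $X$, and has norm at most $\|X\|_r$.
Hence
$$
X=\pi_dX+[Y_1,Z_1]+[Y_2,Z_2],
$$
where $Y_1=\tau h/2$, $Z_1=\alpha e_+-\beta e_-$, $Y_2=\tau e_+$, and $Z_2=\gam e_-$. As functions of $X$,
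each of $\pi_dX$, $Y_i$, $Z_i$ maps the unit ball of $\fp_{2d}$ into that of $\fp_d$ with Lipschitz
constant at most one. By (\ref{power}) and (\ref{commut}), applied in the algebra of Lipschitz maps,
$$
\Big(e^{\pi_dX/n^2}\prod_{i=1}^2e^{Y_i/n}e^{Z_i/n}e^{-Y_i/n}e^{-Z_i/n}\Big)^{n^2}=e^X+O(1/n)
$$
in $\tn{\cdot}_r$. Fix $n$ such that the error is at most $\delta'/2$. Now replace each of the $9n^2$
exponentials by the corresponding value of $\Phi$. By (\ref{tele}) this changes the product by at most
$\delta'/2$ if $\delta$ is small enough, and it turns the product into the transfer matrix of a family of
cost at most $NL$.
\end{proof}

\noindent
The second step removes all errors of low degree.

\begin{lemma}\label{lem:exact}
There is a $\delta_1>0$ with the following property. If $\mathrm P(d,r,\delta_1,L)$ holds, then there is a
family on $\{X\in\fp_d:\|X\|_r\le1/8\}$, of cost at most $2L$, with transfer matrix
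\be
\exp(X+R(X)),\qquad\pi_dR=0,\quad\tn{R}_r\le1.
\ee
\end{lemma}

\begin{proof}
Restrict $\Phi$ to the ball $\|Y\|_r\le1/4$ in $\fp_d$ and set $\Delta=\Phi-\exp$. For small $\delta_1$
both $e^Y$ and $\Phi(Y)$ lie in the convex set $\|G-I\|_r\le1/3$, on which the logarithm has bounded first
and second derivatives. Hence
$$
S(Y)=\log\Phi(Y)-Y=\int_0^1(\mathrm d\log)_{e^Y+s\Delta(Y)}\Delta(Y)\,ds
$$
satisfies $\tn{S}_r\le C\delta_1\le1/8$, and $S(Y)\in\fg_r$ since $\det\Phi(Y)=1$. For $\|X\|_r\le1/8$ the
map $Y\mapsto X-\pi_dS(Y)$ is thus a contraction of our ball into itself. Its fixed point $Y(X)$ has
Lipschitz constant at most $8/7$, and $\Phi(Y(X))=\exp(X+R(X))$ with $R(X)=(1-\pi_d)S(Y(X))$.
\end{proof}

\noindent
The remaining errors have high degree and can be suppressed by slightly decreasing the radius. This
restores the accuracy lost in the first step.

\begin{lemma}\label{lem:double}
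There are $\delta_0\in(0,\delta_1]$ and integers $K,N\ge2$ such that $\mathrm P(d,r,\delta_0,L)$ implies
$\mathrm P(2d,rK^{-1/d},\delta_0,NL)$ for every admissible $d$.
\end{lemma}

\begin{proof}
Using Lemma~\ref{lem:comm} twice, choose $\delta_0\le\delta_1$ and $N_0$ such that
$\mathrm P(d,r,\delta_0,L)$ implies $\mathrm P(4d,r,\delta_1,N_0L)$. Take the family from
Lemma~\ref{lem:exact} for the degree $4d$, and set $r'=rK^{-1/d}$, $n=8K^2$. By (\ref{scale}) we have
$\|X/n\|_r\le\|X\|_{r'}/8$ for $X\in\fp_{2d}$. So for $\|X\|_{r'}\le1$ we may repeat the word belonging to
$X/n$ a total of $n$ times. The result has the transfer matrix
$$
\exp\big(X+nR(X/n)\big).
$$
Since $\pi_{4d}R=0$, another application of (\ref{scale}) gives
$\tn{nR(\cdot/n)}_{r'}\le nK^{-4}=8K^{-2}$. Hence this transfer matrix differs from $e^X$ by at most
$CK^{-2}$ in $\tn{\cdot}_{r'}$. Fix $K$ such that $CK^{-2}\le\delta_0$. The cost is then at most $NL$ with
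an absolute constant $N$.
\end{proof}

\noindent
From now on $\delta_0$, $K$, $N$ denote these constants, and we set
\be
\eta=\frac1{8K^2},\qquad p=\log_2N.
\ee

\begin{theorem}\label{thm:poly}
Suppose $\mathrm P(d_0,rK^{2/d_0},\delta_0,L)$ holds for some admissible $d_0$. Then for every real
$d\ge1$ there is a family on $\{X\in\fg_r:\|X\|_r\le\eta\}$, of cost at most $CLd^p$ at radius $r$, with
transfer matrix
\be\label{poly}
\exp(X+R(X)),\qquad\pi_dR=0,\quad\tn{R}_r\le C.
\ee
In particular, the system is controllable at every radius $r'<r$.
\end{theorem}

\begin{proof}
Set $d_n=2^nd_0$ and $r_n=rK^{2/d_n}$, such that $r_{n+1}=r_nK^{-1/d_n}$. By Lemma~\ref{lem:double},
$\mathrm P(d_n,r_n,\delta_0,N^nL)$ holds for all $n\ge0$. Let $n$ be minimal with $2^n\ge d$, so that
$d_n\ge d$ and $N^n\le(2d)^p$. By (\ref{scale}) we have $\|\pi_{d_n}X\|_{r_n}\le K^2\|X\|_r\le1/8$. Hence we
can compose the family from Lemma~\ref{lem:exact}, whose remainder we call $R_n$, with $\pi_{d_n}$. This
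gives (\ref{poly}) with $R(X)=R_n(\pi_{d_n}X)-(1-\pi_{d_n})X$.

Inserting $tX$ for $X$ and letting $d\to\infty$, we infer from (\ref{scale}) that $X\in\fl_{r'}$ whenever
$\|X\|_r\le\eta$. Since $\fl_{r'}$ is a closed subspace, it equals $\fg_{r'}$.
\end{proof}

\noindent
Conversely, controllability implies the hypothesis of this theorem.

\begin{corollary}\label{cor:poly}
Suppose the system is controllable at radius $r_*$ and let $0<r_-\le r_+<r_*$. Then the conclusion of
Theorem~\ref{thm:poly} holds for all $r\in[r_-,r_+]$ with one and the same $L$ (depending on the system and
on $r_\pm$).
\end{corollary}

\begin{proof}
Choose an admissible $d_0$ with $r_+K^{2/d_0}\le r_*$. By Lemma~\ref{lem:lie}~(iii) the exponential map is
attainable in $\cM_{r_*}$ on the unit ball of $(\fp_{d_0},\|\cdot\|_{r_-})$. Take a family which
approximates it within $\delta_0$. As the norms increase with the radius, its restrictions show that
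$\mathrm P(d_0,s,\delta_0,L)$ holds for all $s\in[r_-,r_*]$.
\end{proof}

\section{Adding one energy}
\label{sec:add}

This section is devoted to Lemma~\ref{lem:add}. We treat both parts together: in case (i) we set $k_0=0$
and $\cE\equiv E_{m+1}$, and in case (ii) we set $m=0$. The discs $D(E_j,0,\rho_j)$, $j\le m$, will be
called the old discs. To begin with, we add only the jet obtained from (\ref{magdisc}) by putting
$k=k_0+z$ and $z^2=0$.

\begin{lemma}\label{lem:jet}
The system consisting of the old discs and this jet is controllable at radius one.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:lie} and its notation. The zero word of length $s$ has the transfer matrix
$F(s)=e^{sX_0}$, where $X_0=e_++q_0e_-$. On the jet we have $q_0=-\omega^2$ with
$\omega^2=\cE(k_0)-k_0^2>0$, since the coefficient $2k_0-\cE'(k_0)$ of $z$ vanishes. Thus, after a fixed
change of basis, the jet component of $F(s)$ is a rotation $O(s)$, independent of $z$, with period
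$\ell=2\pi/\omega$.

\emph{Step 1: In case (i) we have $T_v\in\Gamma$ for every word $v$.}
Let $0<\kappa<1$. By (\ref{cut}) and controllability of the old discs there is a word $u$ such that
$G=T_uT_vF(\ell)$ is within $\kappa$ of $I$ on the old discs. (If $m=0$, take the empty word.) For
$0\le s<\ell$,
$$
G_s=F(s)T_uT_vF(\ell-s)=F(s)GF(s)^{-1}
$$
is again a transfer matrix, and it equals $I+O(\kappa)$ on the old discs, uniformly in $s$ and $u$. We read
the index $s$ modulo $\ell$. Changing the sign of a word replaces $k$ by $-k$, that is, $z$ by $-z$ in
every component. We indicate this operation by a check accent and note that it preserves the norm.

We have no bound for the jet component $M_0+zM_1$ of $G$. However, $M_0=O(\alpha)DO(\beta)$ with a diagonal
matrix $D$ of determinant one, and $DO(\ell/4)D=O(\ell/4)$. Hence, for $t=\alpha+\beta-\ell/4$, the product
$O(t)M_0O(-t)M_0$ is a rotation $O(\gam)$. So there is a matrix $Y$ such that the jet component of
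$G_{s+t}G_s$ is
$$
O(s)\,O(\gam)(I+zY)\,O(-s)
$$
for all $s$. Consequently, the jet component of $\check G_{\gam+t}\check G_\gam G_tG_0$ is
$$
O(2\gam)(I-zY)O(-\gam)\,O(\gam)(I+zY)=O(2\gam).
$$
This product equals $I+O(\kappa)$ on the old discs and has the form $T_{\ti u}T_vF(\ell)$ for some word
$\ti u$. Letting $\kappa\to0$ along a suitable sequence, it converges to an element $Q$ which is the
identity on the old discs and a rotation on the jet. Thus $Q$ and $Q(T_vF(\ell))^{-1}$ are attainable.
Since $Q^{-1}$ is a limit of positive powers of $Q$, we conclude that
$T_v^{-1}=F(\ell)\,Q^{-1}\,Q(T_vF(\ell))^{-1}$ is attainable.

\emph{Step 2: The Lie algebra in case (i).}
Let $w$ be a word of length one with $T_w\in\Gamma$, and let $\phi\in C_c^\infty((0,1))$ be real. For small
$s$ the words $w+s\phi$ form a family. By (\ref{wronski}) and Lemma~\ref{lem:lie}~(ii) we obtain
$\int_0^1\phi(x)Z(w,x)dx\in\fl_1$, where
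$$
Z(w,x)=(w(x)-k)\,T_w(x)^{-1}e_-T_w(x).
$$
Since $\fl_1$ is closed, $Z(w,x)\in\fl_1$ for all $x\in[0,1]$. The choice $w=0$, $x=0$ gives
$ke_-\in\fl_1$. Next fix $x\in(0,1)$ and choose $\phi$ with $0\le\phi\le1$ and $\phi(x)=1$. By Step~1 we may
insert $w=s\phi$, and hence $\fl_1$ contains
$$
\frac{\partial}{\partial s}Z(s\phi,x)\Big|_{s=0}=e_-+O(x),
$$
where the error is uniform in $\phi$. Letting $x\to0$ shows $e_-\in\fl_1$. Therefore $\fl_1$ also contains
$$
[X_0,e_-]=h,\qquad[h,X_0]=2e_+-2q_0e_-,\qquad[h,[h,X_0]]=4e_++4q_0e_-.
$$
Thus $\slt\subseteq\fl_1$, and $fe_-\in\fl_1$ implies $f\in\cB$. We conclude that $\cB$ contains $1$, $k$,
$q_0$, and hence also $k^2-q_0=(E_1,\dots,E_{m+1})$. As the energies are distinct, these elements generate
all tuples of polynomials, and $\fl_1=\fg_1$.

\emph{Step 3: Case (ii).}
If $k_0=0$, the jet is the same as for the constant energy $\cE(0)$, and we are in case (i) with $m=0$.
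Let $k_0\ne0$. By periodicity $F(s)\in\Gamma$, and as in Step~2 the zero word gives $ke_-\in\fl_1$. Taking
two commutators with $X_0=e_+-\omega^2e_-$ we find $k\in\cB$. Since $k$ and $k^2$ span $\R[z]/(z^2)$, the
claim follows.
\end{proof}

\noindent
It remains to pass from the jet to a disc of size $\rho$. This will require about $1/\rho$ repetitions of a
word, which must therefore be very accurate on the old discs. At the same time the word must be short,
because we have no direct control over its terms of order $(k-k_0)^2$. Theorem~\ref{thm:poly} allows us to
meet both requirements.

\begin{proof}[Proof of Lemma~\ref{lem:add}]
Fix $\theta<b<c<1$ and $M\in\N$ with $\theta<bK^{-2/M}$. For small $\rho>0$ consider the system
$\mathcal S_\rho$ consisting of the old discs, with weight one, and the new disc $D(\cE,k_0,\rho)$, with
weight $M$. We claim that $\mathcal S_\rho$ satisfies $\mathrm P(M,b,\delta_0,L')$ for some $L'$ if $\rho$
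is small enough. By Theorem~\ref{thm:poly} it is then controllable at radius $\theta$. This is the
assertion of the lemma, with $\theta^M\rho$ in place of $\rho$. In what follows $C$ denotes constants
independent of $\rho$.

An element of $\fp_M$ for $\mathcal S_\rho$ has the form $X=(X_{\rm old},Y_0+zY_1)$. We associate with it
the element $\hat X=(X_{\rm old},Y_0+zY_1/\rho)$ for the system of Lemma~\ref{lem:jet}. The map
$X\mapsto\hat X$ is linear and $\|\hat X\|_c\le b^{-M}\rho^{-1}\|X\|_b$. Set
$$
n=\big\lceil b^{-M}(\eta\rho)^{-1}\big\rceil,\qquad d=\log^2(1/\rho).
$$
By Lemma~\ref{lem:jet} and Corollary~\ref{cor:poly} we have the family (\ref{poly}) at radius $c$ and degree
$d$. For $\|X\|_b\le1$ let $w_X$ be the word belonging to $\hat X/n$. This is a family of cost at most
$L=Cd^p$ for the system of Lemma~\ref{lem:jet}. We will show that its $n$-fold repetition proves our claim.

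On the old discs we have $T_{w_X}^n=\exp(X+nR(\hat X/n))$, and by (\ref{scale}) the second term in the
exponent is bounded in $\tn{\cdot}_b$ by $Cn(b/c)^d$, which tends to zero as $\rho\to0$.

On the new disc we regard $T_{w_X}(x)$ as a function of $k$. At $k=k_0$ this matrix, and hence its inverse,
is bounded by $L$, and also $|w_X|\le L$. Thus (\ref{wronski}) and Gronwall's inequality show that both are
bounded by $CL$ for complex $k$ with $|k-k_0|\le C^{-1}L^{-3}$. Using (\ref{wronski}) once more, we obtain
for these $k$
$$
\|T_{w_X}-T_{w_{X'}}\|\le CL^3\|w_X-w_{X'}\|_{L^1}\le CL^4\|X-X'\|_b.
$$
Since $\rho L^3\to0$, Cauchy's estimates show that the terms of order at least two in $z=(k-k_0)/\rho$
contribute at most $CL^4(\rho L^3)^2$ to $\tn{T_{w_X}}_b$. The terms of order zero and one agree with those
of $e^{X/n}$, because $R$ vanishes on the jet, and the remaining terms of $e^{X/n}$ are $O(n^{-2})$. Hence,
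on the new disc,
$$
\tn{T_{w_X}-e^{X/n}}_b\le CL^{10}\rho^2=o(1/n).
$$
As $\tn{e^{X/n}}_b\le e^{2/n}$, it follows from (\ref{tele}) that $\tn{T_{w_X}^n-e^X}_b\to0$ there as well.
\end{proof}

\section{Construction of the coefficient}
\label{sec:constr}

We can now balance the polynomial cost of our corrections against a geometric decay of the solutions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $r_n=1+1/n$ and note $\log(r_n/r_{n+1})\ge(2n)^{-2}$. By Corollary~\ref{cor:poly} and (\ref{scale})
there are, for every $m$, constants $C_m$ and $n_m^*$ such that the following holds for the system of the
first $m$ discs. If $n\ge n_m^*$, $0<\delta\le1/2$, and $X\in\fg_{r_n}$ with $\|X\|_{r_n}\le\eta$, then there
is a word $v$ with
\be\label{step}
\|T_v-e^X\|_{r_{n+1}}\le\delta,\qquad\text{cost of }v\ \le\ C_m\big(n^2\log(1/\delta)\big)^p.
\ee
Observe that a word of cost $L$ contributes at most $L^3\alpha^2$ to $\int|\psi|^2dx$ for $|z|\le1$, if
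$(\psi,\psi')$ has norm $\alpha$ at its beginning.

Let $D=e^{\eta h/2}$. We say that a word $w$ is of type $(m,n)$, where $n\ge n_m^*$, if on the first $m$
discs
\be\label{type}
T_w=G\Lambda,\qquad\|G-I\|_{r_n}\le\eta/10,\qquad\Lambda=(D^{a_1},\dots,D^{a_m}),
\ee
with integers $a_j\ge0$. At the end of such a word the vector $(\psi,\psi')$ has norm at most
$2e^{-\eta a_j/2}$ on the $j$-th disc. The empty word is of type $(1,n_1^*)$. We will extend words in two
ways.

\emph{Decay step.} Let $w$ be of type $(m,n)$. Then $DG^{-1}=e^X$ with $X\in\fg_{r_n}$,
$\|X\|_{r_n}\le\eta$. Choose $v$ as in (\ref{step}) with $\delta=\eta/20$. Then $T_{vw}=G'D\Lambda$, where
$$
G'-I=(T_v-DG^{-1})GD^{-1}
$$
has norm at most $\eta/10$ at radius $r_{n+1}$. So $vw$ is of type $(m,n+1)$ and every $a_j$ has increased
by one. We have $|v|\le CC_mn^{2p}$, and the contribution of $v$ to the integral on the $j$-th disc is at
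most
\be\label{contrib}
CC_m^3n^{6p}e^{-\eta a_j}.
\ee

\emph{Admission step.} Let $w$ be of type $(m,n)$ with $n\ge n_{m+1}^*$, and let $U$ be its transfer matrix
on disc $m+1$. By (\ref{cut}) we can write $U^{-1}=e^{X_J}\cdots e^{X_1}$ with $\|X_i\|_{r_n}\le\eta$ and
$1\le J\le C_m'(1+|w|)$, where $C_m'$ depends only on $m$. Extend $X_1,\dots,X_J$ by zero to the first $m$
discs, and let $X_0$ be $-\log G$ on the first $m$ discs and zero on the last one. Then
$e^{X_J}\cdots e^{X_0}\,(G,U)=I$. Choose words $v_0,\dots,v_J$ as in (\ref{step}), for $m+1$ discs, with
$\delta=8^{-J}\eta/20$. All factors have norm at most two, and hence (\ref{tele}) gives
$$
\|T_{v_J}\cdots T_{v_0}\,(G,U)-I\|_{r_{n+1}}\le(J+1)2^J\delta\cdot2^{J}\le\eta/10.
$$
So $v_J\cdots v_0w$ is of type $(m+1,n+1)$, with $a_1,\dots,a_m$ unchanged and $a_{m+1}=0$. On the first $m$
discs the matrices $T_{v_i}$, $i\ge1$, are within $\delta$ of $I$, so that all products
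$T_{v_i}\cdots T_{v_0}G$ are bounded by $8$ there. Therefore the contribution of this step to the integral
on the $j$-th disc, $j\le m$, is at most
\be\label{contrib2}
CC_{m+1}^3J\,(n^2J)^{3p}e^{-\eta a_j}.
\ee

Now suppose disc $m$ has just been admitted, resulting in a word of type $(m,n_m)$. Perform decay steps until
we reach a word $w$ of type $(m,n)$. Then $a_j\ge n-n_m$ for all $j\le m$, while $|w|$, and hence $J$, is
$O(n^{2p+1})$ as $n\to\infty$. Thus we can choose $n>\max(n_m,n_{m+1}^*)$ so large that (\ref{contrib2}) is
at most $2^{-m}$ and, with the constant from (\ref{contrib}),
$$
\sum_{i>n}CC_{m+1}^3\,i^{6p}e^{-\eta(i-1-n_m)}\le2^{-m}.
$$
At this point we admit disc $m+1$ and repeat the procedure. On the first $m$ discs, this admission step and
all decay steps up to the next admission together contribute at most $2^{1-m}$. Hence the integral on the
$j$-th disc is bounded, uniformly for $|z|\le1$, by the contribution of the finite word preceding the
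admission of disc $j+1$ plus $\sum_{m\ge j}2^{1-m}$. If there are only finitely many discs, we continue with
decay steps after the last admission, and the bounds (\ref{contrib}) are summable.

Finally, $a_1\to\infty$, so that the transfer matrices (\ref{type}) are unbounded on the first disc. Hence
the lengths of our words tend to infinity, and they define a function on all of $(0,\infty)$.
\end{proof}

\section{Appendix: Product formulas and attainable directions}
\label{sec:lie}

Here we gather the elementary facts used above. In any unital Banach algebra,
\be\label{tele}
\|F_n\cdots F_1-G_n\cdots G_1\|\le n\mu^{n-1}\max_i\|F_i-G_i\|,
\ee
if all factors have norm at most $\mu$. Taking $G_i=e^{X/n}$ we see that, for $\alpha\le1$,
\be\label{power}
\|F-I-X/n\|\le\alpha/n\quad\text{implies}\quad\|F^n-e^X\|\le C(\alpha+1/n),
\ee
where $C$ depends only on a bound for $\|X\|$. In particular,
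\be\label{trotter}
e^{X_1+\dots+X_m}=\lim_{n\to\infty}\big(e^{X_1/n}\cdots e^{X_m/n}\big)^n.
\ee
Moreover, expanding the exponentials gives
\be\label{commut}
e^{tY}e^{tZ}e^{-tY}e^{-tZ}=I+t^2[Y,Z]+O(t^3),\qquad|t|\le1,
\ee
with a constant depending only on bounds for $\|Y\|$ and $\|Z\|$.

We also used that $\log G\in\fg_r$ if $G\in\cM_r$, $\det G=1$, and $\|G-I\|_r\le1/3$. Indeed, the trace $f$
of $\log G$ satisfies $e^f=1$ and $\|f\|_r<1$. Since $\sum_{n\ge0}f^n/(n+1)!$ is then invertible, $f=0$.

The following lemma is a version, with Lipschitz parameters, of the saturation principle of geometric
control theory (cf.\ \cite{jk}). Let $\Gamma$ be the group of all invertible $G\in\cM_r$ for which both $G$
and $G^{-1}$ are attainable, and let $\cB$ be the set of scalar tuples $f$ with $f\,\slt\subseteq\fl_r$.

\begin{lemma}\label{lem:lie}
\begin{enumerate}
\item[(i)] $\fl_r$ is a closed real Lie subalgebra of $\fg_r$, invariant under conjugation by $\Gamma$. If
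$e^{sX_0}\in\Gamma$ for all $s\ge0$, then $[X_0,\fl_r]\subseteq\fl_r$.
\item[(ii)] If $\gam(s)$, $|s|\le s_0$, is the transfer matrix of a family, is of class $C^2$, and
$\gam(0)\in\Gamma$, then $\gam(0)^{-1}\gam'(0)\in\fl_r$.
\item[(iii)] The exponential map is attainable on every bounded subset of a finite dimensional subspace of
$\fl_r$, equipped with any norm.
\item[(iv)] $\cB$ is a closed real algebra. If it contains all tuples of polynomials, then $\fl_r=\fg_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Attainability is preserved under products, limits, and composition with Lipschitz maps of the parameter.
Thus $\fl_r$ is closed and invariant under $\Gamma$, and $e^{tcX}=(e^{tcX/n})^n$ shows that it is invariant
under real scalars. It is closed under sums by (\ref{trotter}), and under brackets since
$$
e^{t[Y,Z]}=\lim_{n\to\infty}\big(e^{tY/n}e^{Z/n}e^{-tY/n}e^{-Z/n}\big)^{n^2}
$$
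by (\ref{power}) and (\ref{commut}), all limits being taken in the algebra of Lipschitz functions of $t$.
Differentiating $e^{sX_0}Ye^{-sX_0}$ at $s=0$ completes the proof of (i).

For (ii) let $X=\gam(0)^{-1}\gam'(0)$, which is traceless. Then
$\gam(0)^{-1}\gam(t/n)=I+tX/n+O(n^{-2})$ in $\tn{\cdot}_r$, and (\ref{power}) applies. Item (iii) follows from
(\ref{trotter}) after expanding in a basis. Finally, (iv) follows from $[fY,gZ]=fg[Y,Z]$ and
$[\slt,\slt]=\slt$.
\end{proof}

\end{document}
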